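\documentclass{amsart}
\usepackage{amssymb}
\def \d{\delta}
\def \ra{\rightarrow}
\def \cO{\mathcal O}
\def \cF{\mathcal F}
\def \cL{\mathcal L}
\def \cX{\mathcal X}
\def \cC{\mathcal C}
\def \bA{{\mathbb A}}
\def \bP{{\mathbb P}}
\def \bG{{\mathbb G}}
\def \bE{{\mathbb E}}
\def \tX{\tilde{X}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Arithmetic jet differentials]{Arithmetic differential equations\\ on varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

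\begin{abstract}
Arithmetic differential functions on Abelian varieties come from cocycles, and Buium and Dupuy showed that $GL_n$ has essentially no such cocycles. We prove that, modulo $p$, positivity of the canonical bundle can take the place of a group structure. Let $X$ be a variety of general type, of any dimension. At almost all primes, the $\d$-functions modulo $p$ embed the $p$-jet space of a fixed order over the complement of a hypersurface of bounded degree. In particular all complete curves in that jet space lie over the hypersurface, which is an analogue for $p$-jets of the Green--Griffiths--Lang conjecture. These results follow from a generic base point freeness theorem for arithmetic jet differentials, whose counterpart for ordinary jets is false. The main new tool is a Roth lemma for Witt vectors.
\end{abstract}

\maketitle

\section{Introduction and main results}

Buium's theory of arithmetic differential equations \cite{char, book} uses the Fermat quotient as a derivative. Its Diophantine applications rest on the existence of enough $\d$-functions, that is, global functions on $p$-jet spaces. On Abelian varieties these are supplied by the arithmetic Manin maps \cite{char}, which are cocycles with values in the Lie algebra. Buium and Dupuy \cite{adel1} looked for a non-commutative version and found that every such cocycle on $GL_n$ comes from the determinant, up to a coboundary. On the other hand a curve of genus at least $2$ has plenty of $\d$-functions, because its $p$-jet spaces are affine \cite{pjets}. This suggests that outside the commutative world $\d$-functions should be sought in the positivity of the canonical bundle. We show that this works in every dimension, modulo $p$ and away from a hypersurface.

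Let $p$ be an odd prime, $k$ an algebraic closure of ${\mathbb F}_p$, and $R$ the ring of Witt vectors of $k$. Let $\phi$ be the Frobenius of $R$ and $\d x=(\phi(x)-x^p)/p$. For a smooth scheme $X$ over $R$ we write $X_0$ for its special fiber, and
$$\pi:J^r_0(X)\ra X_0$$
for the special fiber of its $p$-jet space of order $r$. A global function on some $J^r_0(X)$ is called a {\it $\d$-function mod $p$}; it defines a map $X(R)\ra k$. If $y$ is a tuple of \'etale coordinates on $X$ then its Witt components $y_1,\dots,y_r$ are coordinates on the fibers of $\pi$; cf.\ section 2.

\begin{definition}\label{jetdiff}
Give the entries of $y_i$ the {\it weight} $ip^i$, and give functions on $X_0$ the weight $0$. Let $\cL$ be a line bundle on $X_0$. An {\it arithmetic jet differential} of order $r$ and weight $\leq m$, with values in $\cL$, is a section of $\pi^*\cL$ on $J^r_0(X)$ which is locally a polynomial of weight $\leq m$ in $y_1,\dots,y_r$.
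\end{definition}

We shall let $p$ vary. Throughout the paper $A$ is a finitely generated domain of characteristic zero and $\cX$ is a smooth projective $A$-scheme with geometrically connected fibers of dimension $d\geq 1$. We denote by $H$ a very ample line bundle and by $K$ the canonical bundle, and we use additive notation for line bundles. A {\it specialization} of $\cX$ is an $R$-scheme $X=\cX\otimes_A R$ obtained from some prime $p$ and some homomorphism $A\ra R$. A statement holds for {\it almost every} specialization if it holds whenever a certain fixed non-zero element of $A$ becomes a unit in $R$. For a variety over a number field this means that finitely many primes are excluded.

Our main result needs no hypothesis on $K$.

\begin{theorem}\label{main}
For every integer $e\geq 1$ there are integers $r,\Lambda,B\geq 1$ with the following property. For almost every specialization $X$ there exist an integer $t\geq 1$ and a divisor $Y\in|BH|$ on $X_0$ such that the arithmetic jet differentials of order $r$ and weight $\leq \Lambda t$, with values in $t(H-eK)$, have no common zero in $\pi^{-1}(X_0\setminus Y)$.
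\end{theorem}

When $K$ is big and $e$ is large the bundle $H-eK$ is negative, and we obtain the result announced in the abstract. Its last assertion concerns the linear arithmetic differential equations $\d u=\alpha u^{(p)}$ of \cite{adel2, adel3}. Here and below, a superscript $(p^i)$ means that every entry is raised to the power $p^i$.

\begin{theorem}\label{gentype}
Assume the generic fiber of $\cX$ is of general type. Then there are integers $r,B\geq 1$ such that for almost every specialization $X$ there is a divisor $Y\in |BH|$ on $X_0$ with the following properties.

1) For all $r'\geq r$ the map $J^{r'}_0(X)\ra \Spec \cO(J^{r'}_0(X))$ is an open immersion on $\pi^{-1}(X_0\setminus Y)$. In particular the $\d$-functions mod $p$ separate the points of $X(R)$ that do not reduce into $Y$.

2) Every complete curve in $J^r_0(X)$ lies over $Y$.

3) Suppose $X$ is embedded in $\bP^{n-1}_R$ by $H$ and is defined there by forms of degree $m$. Let $\alpha\in {\mathfrak{gl}}_n(R)$. Among the points of $X(R)$ that do not reduce into $Y$, at most $(mp^r)^d\deg X$ are represented by a unimodular column vector $u$ with $\d u=\alpha u^{(p)}$.
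\end{theorem}

Theorem \ref{main} also controls curves in $J^r_0(X)$ that are not complete. Let $C$ be a smooth projective connected curve over $k$ and let $z$ be a rational map from $C$ to $J^r_0(X)$. Then $f=\pi\circ z$ extends to a morphism $C\ra X_0$. For $c\in C$ choose \'etale coordinates $y$ around $f(c)$, and let $N_c$ be the least non-negative rational number such that, for all $i$, the entries of $y_i(z)$ have poles of order $\leq ip^iN_c$ at $c$. This number does not depend on $y$. We call $N(z)=\sum N_c\, c$ the {\it polar divisor} of $z$.

\begin{theorem}\label{height}
Let $e,r,\Lambda,X,Y$ be as in Theorem \ref{main}. Let $C$ have genus $g$ and let $f:C\ra X_0$ be a morphism with $f(C)\not\subset Y$.

1) If $f=\pi\circ z$ as above then
$$e\deg f^*K\leq \deg f^*H+\Lambda\deg N(z).$$

2) If $f$ lifts to a morphism from a smooth proper curve over $R/p^{r+1}R$ to $X$ then
$$e\deg f^*K\leq \deg f^*H+4\Lambda g.$$
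\end{theorem}

Reduction modulo a large prime gives a by-product in characteristic zero.

\begin{corollary}\label{complex}
Let $X$ be a smooth complex projective variety, $H$ a very ample line bundle, and $e\geq 1$. There are a constant $\Lambda$ and a proper closed subset $Z\subset X$ such that $e\deg f^*K\leq \deg f^*H+4\Lambda g$ for every morphism $f$ from a smooth projective curve of genus $g$ to $X$ whose image is not contained in $Z$.
\end{corollary}

\begin{remark}\

1) Complete subvarieties of $p$-jet spaces are central to the proofs of the Manin--Mumford conjecture by Raynaud \cite{raynaud} and Buium \cite{pjets}; see \cite{DP} for a recent application to Mordell--Lang. In higher dimension, Scarponi \cite{scarponi} treated subvarieties of Abelian varieties with trivial stabilizer. Theorem C of Miller and Morrow \cite{MM} asserts that $J^1_0(X)$ is affine if $X_0$ has ample cotangent bundle and $X$ contains a smooth $R$-curve of genus $g\geq 2$ with $p>2d^2g$. We use none of these results, and we assume nothing about $1$-forms or the cotangent bundle.

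2) Assertion 2) of Theorem \ref{gentype} is modeled on the conjecture of Green--Griffiths and Lang \cite{GG, lang}, with complete curves in $J^r_0(X)$ in the role of entire curves. Such curves may have any genus and need not lift to characteristic zero. For instance, if $X$ is a projective space or an Abelian scheme then {\it every} curve in $X_0$ is the image of a complete curve in $J^r_0(X)$: use Teichm\"uller lifts in the first case and multiplication by $p^r$ in the second.

3) Theorem \ref{main} is false for ordinary jets. A jet differential with values in a negative line bundle vanishes on all constant jets. Even if these are discarded, the common zeros can dominate $X$ in every order, by Diverio and Rousseau \cite{DR}. The arithmetic case is better because $\d$ is not additive.

4) For $X$ of general type, Corollary \ref{complex} bounds the degree of a curve outside a proper closed subset linearly in its genus. Such bounds go back to Bogomolov \cite{bogomolov}, for surfaces with $c_1^2>c_2$. For recent work on the complex hyperbolicity of surfaces see \cite{surfaces}.

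5) Several ideas in the proof are borrowed. We construct one jet differential by adapting Demailly's probabilistic argument \cite{demailly}, of which Cadorel \cite{cadorel} gave an algebraic version valid in every characteristic. We then differentiate it to get more, as in Siu's strategy for generic hypersurfaces \cite{siu, DMR}. The comparison of multiplicities with degrees in Lemma \ref{roth} follows Faltings' product theorem \cite{faltings} and Philippon's zero estimates \cite{philippon}. The new point is that on the group of Witt vectors the Cartier operator turns this comparison into a gain of a factor $p$.

6) We do not prove that our functions lift to $\d$-functions with values in $R$, nor that $Y$ can be chosen independently of $p$.
\end{remark}

Section 2 collects what we need about Witt vectors and $p$-jets. The proofs of the results above are in section 3.

\section{Review of $p$-jets}

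Fix $r\geq 1$. For a $k$-algebra $S$ let $W(S)$ be the ring of Witt vectors $a=(a_0,\dots,a_r)$ of length $r+1$. Let $V$ be the Verschiebung and let $[\ ]$ denote Teichm\"uller lifts. If $a_j$ and $b_j$ are given the degree $p^j$ then the $i$-th component of $a+b$ is homogeneous of degree $p^i$. Moreover
\begin{equation}\label{witt}
([c]a)_i=c^{p^i}a_i,\qquad V^i[c]\cdot V^j[c']=V^{i+j}[c^{p^j}c'^{\,p^i}].
\end{equation}
In particular the $(r+1)$-st power of the ideal $VW(S)$ is zero.

The scheme $J^r_0(X)$ is the Greenberg transform of $X$: it represents the functor $S\mapsto X(W(S))$; cf.\ \cite{pjets} and \cite[12.8]{borger}. The reader may take this as the definition. It makes sense for smooth schemes over $R/p^{r+1}R$ as well. By a {\it chart} we mean an affine open set $U\subset X$ with an \'etale map $y:U\ra \bA^d$. Evaluating $h\in\cO(U)$ at the universal point gives a Witt vector $(h_0,\dots,h_r)$ of functions on $J^r_0(U)$, and
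$$\cO(J^r_0(U))=\cO(U_0)[y_1,\dots,y_r],$$
where each $y_i$ is a $d$-tuple of indeterminates.

\begin{lemma}\label{weights}
For $h\in \cO(U)$ and $1\leq i\leq r$ we have
$$h_i=(\partial h/\partial y)^{(p^i)}y_i+Q_i,$$
where $Q_i\in \cO(U_0)[y_1,\dots,y_{i-1}]$ has weight $\leq ip^i$.
\end{lemma}

{\it Proof}. By the homogeneity of addition and by (\ref{witt}), the Witt vectors $a$ such that $a_i$ has weight $\leq ip^i$ for all $i$ form an $R$-subalgebra of $W(\cO(J^r_0(U)))$. It contains the values of the coordinates $y$, and it maps onto $\cO(U_0)$ with nilpotent kernel. Since $y$ is \'etale, it contains the value of $h$. Finally, adding $V^i[v]$ to $y$ adds $(\partial h/\partial y)V^i[v]$ to $h$ modulo $V^{i+1}$. By (\ref{witt}) this gives the term in $y_i$. \qed

\medskip

It follows that weights and polar divisors do not depend on the chart. The polynomials of weight $\leq m$ form a vector bundle $\cF_m\subset \pi_*\cO$ on $X_0$. Order monomials lexicographically by their degrees in $y_r,\dots,y_1$. By Lemma \ref{weights} this defines a filtration of $\cF_m$ with quotients
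\begin{equation}\label{graded}
\bigotimes_{i=1}^r \Sym^{l_i}(F^{i*}\Omega_{X_0}),\qquad \sum_i ip^il_i\leq m,
\end{equation}
where $F$ is the absolute Frobenius.

Next consider the algebraic group $\bG=W^d=J^r_0(\bA^d)$ over $k$. Its coordinates are $x_{ij}$, with $0\leq i\leq r$ and $1\leq j\leq d$. We say that $x_{ij}$ has {\it level} $i$ and {\it degree} $p^i$. Degrees of polynomials on $\bG$ will always be taken in this sense; they are not to be confused with weights. For a polynomial $P$ and $z\in\bG(k)$, the {\it index} $\ind_zP$ is the least degree of a monomial in $w$ occurring in $P(z+w)$, where $+$ is Witt addition. The same definition applies to functions on a scheme \'etale over $\bG$, using power series in $w$. It also applies to sections of line bundles, since units have index $0$.

The differential forms
$$\theta_{ij}=\sum_{l=0}^i x_{lj}^{p^{i-l}-1}dx_{lj}$$
on $\bG$ go back to Serre \cite{serre}. They are translation invariant, because $\theta_{ij}$ is the reduction of $p^{-i}$ times the differential of a ghost component. At the origin $\theta_{ij}=dx_{ij}$.

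Finally recall the Cartier operator $\cC$ on the closed $1$-forms of a finitely generated field over $k$ \cite{cartier}. It is additive and satisfies $\cC(h^p\theta)=h\,\cC\theta$, $\cC(dh)=0$, and $\cC(h^{p-1}dh)=dh$. For every $k$-derivation $\xi$ and every closed form $\theta$ one has
\begin{equation}\label{cartier}
\theta(\xi^p)=(\cC\theta)(\xi)^p+\xi^{p-1}(\theta(\xi)).
\end{equation}
On any subvariety of $\bG$ the forms $\theta_{ij}$ are closed and $\cC\theta_{i+1,j}=\theta_{ij}$.

\section{Proofs of Theorems \ref{main}, \ref{gentype}, and \ref{height}}

We begin with the Roth lemma for Witt vectors.

\begin{lemma}\label{roth}
Given $d,r\geq 1$ and $\lambda\geq 1$ there are integers $B_0,B_1$ with the following property. Let $p>B_0$, let $\sigma>0$, and let $P\neq 0$ be a polynomial on $\bG$ of degree $\leq \lambda\sigma$. Then the set $\{z;\ \ind_zP\geq\sigma\}$ is mapped by $x_0:\bG\ra\bA^d_k$ into a hypersurface of degree $\leq B_1$.
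\end{lemma}

{\it Proof}. Set $N=d(r+1)$ and $\eta=\sigma/(N+1)$, and take $B_0\geq N!((N+1)\lambda)^N$. Write $P(x+w)=\sum P_\alpha(x)w^\alpha$, and let $\deg\alpha$ be the degree of $w^\alpha$. Since addition is homogeneous and associative we have
$$\deg P_\alpha\leq\lambda\sigma,\qquad \ind_zP_\alpha\geq \ind_zP-\deg\alpha.$$
For $1\leq l\leq N+1$ let $I_l$ be the ideal generated by the $P_\alpha$ with $\deg\alpha<l\eta$. Its zero set is $Z_l=\{z;\ \ind_zP\geq l\eta\}$, which has dimension $<N$. A point of $Z_{N+1}$ lies on a nested sequence of irreducible components of $Z_{N+1}\subset\dots\subset Z_1$, and two consecutive members of this sequence coincide. So it suffices to consider the common irreducible components $Z$ of $Z_l$ and $Z_{l+1}$, for $1\leq l\leq N$. Fix one, let $c$ be its codimension, and let $\ell$ be the length of $\cO_{\bG,Z}/I_l$.

We attach to $Z$ two sets of indices $(i,j)$, each with $\dim Z$ elements. Call a set $T$ {\it adapted} to $Z$ if for each $i$ its coordinates of level $\leq i$ form a transcendence basis of the subfield $k(x_0,\dots,x_i)$ of $k(Z)$. Adapted sets exist; fix one. Next let $\Theta_i\subset\Omega_{k(Z)/k}$ be the span of $\theta_{i1},\dots,\theta_{id}$, and write $\Theta_{\geq i}$ and $\Theta_{<i}$ for the evident sums. Choose $S$ such that, for each $i$, the forms $\theta$ indexed by the elements of $S$ of level $\geq i$ are a basis of $\Theta_{\geq i}$. For any set of indices let $\|\cdot\|$ denote the product of the corresponding degrees, and let a prime denote the complement.

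We first bound $\ell$ from below. Let $z$ be a general point of $Z$ and use the coordinates $w=x-z$ at $z$. By invariance $dw_{ij}=\theta_{ij}$ at $z$, so $w_S$ is a regular system of parameters on $Z$. The ring $\cO_{\bG,z}/I_l$ is Cohen--Macaulay with support $Z$, because $z$ is general. Hence $\ell$ equals the length of $\cO_{\bG,z}/(I_l,w_S)$. The generators of $I_l$ have index $>\eta$ at $z\in Z_{l+1}$. So the monomials in $w_{S'}$ of degree $\leq\eta$ are linearly independent in that ring, and
$$\ell\geq \frac{\eta^c}{c!\,\|S'\|}.$$

For an upper bound, view $Z$ as an isolated zero of $I_l$ in the affine space with coordinates $x_{T'}$ over the field $k(x_T)$. Its local ring has dimension $\ell\,[k(Z):k(x_T)]$ over that field. The substitution $x_{ij}=u_{ij}^{p^i}$, for $(i,j)\in T'$, is finite and flat of degree $\|T'\|$. It turns the generators of $I_l$ into polynomials of ordinary degree $\leq\lambda\sigma$, whose isolated zeros have total length $\leq(\lambda\sigma)^c$ by B\'ezout's inequality. Since $\|T'\|/\|S'\|=\|S\|/\|T\|$ we obtain
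\begin{equation}\label{bezout}
\sum_Z\ [k(Z):k(x_T)]\cdot\frac{\|S\|}{\|T\|}\leq c!\,(\lambda\sigma/\eta)^c\leq B_0.
\end{equation}
Here $l$ and $T$ are fixed, $S$ depends on $Z$, and the sum is over all common components $Z$ of $Z_l$ and $Z_{l+1}$ to which $T$ is adapted.

Now we compare $S$ with $T$. The space $\Theta_{<i}$ is spanned by the differentials of the coordinates of level $<i$. Hence $\dim\Theta_{<i}\leq \#T_{<i}$ and
\begin{equation}\label{compare}
\#S_{\geq i}=\dim\Theta_{\geq i}\geq\dim Z-\dim\Theta_{<i}\geq \#T_{\geq i}.
\end{equation}
We have $\log_p\|S\|=\sum_{i\geq 1}\#S_{\geq i}$, and likewise for $T$. So $\|S\|/\|T\|$ is a non-negative power of $p$. As $p>B_0$, it equals $1$ by (\ref{bezout}). Therefore equality holds throughout (\ref{compare}), which means that
\begin{equation}\label{split}
\Theta_{<i}\cap\Theta_{\geq i}=0,\qquad \dim\Theta_{<i}=\#T_{<i}\qquad (1\leq i\leq r).
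\end{equation}

We claim that $Z$ does not dominate $\bA^d_k$. If it does then $\dim\Theta_0=d$ by (\ref{split}). Suppose $\dim\Theta_i=d$ for some $i<r$. By (\ref{split}) there are derivations $\xi_1,\dots,\xi_d$ of $k(Z)$ which are dual to $\theta_{i1},\dots,\theta_{id}$ and are annihilated by $\Theta_{i+1}$. Formula (\ref{cartier}) gives
$$\theta_{i+1,j}(\xi_{j'}^p)=\theta_{ij}(\xi_{j'})^p,$$
which is the identity matrix. So $\dim\Theta_{i+1}=d$. By induction and (\ref{split}) we get $\dim Z=N$. This is absurd, and the claim follows.

Let $T_0$ be the part of $T$ of level $0$. By the claim there is a coordinate of level $0$ outside $T_0$. Let $Q$ be the irreducible relation on $Z$ between this coordinate and $x_{T_0}$. If we omit from these $\#T_0+1$ coordinates any one that occurs in $Q$, the others can replace $T_0$ in the adapted set $T$. Applying (\ref{bezout}) to the new set, we see that $Q$ has degree $\leq B_0$ in the omitted coordinate. So $\deg Q\leq dB_0$. By (\ref{bezout}) again, there are at most $N2^NB_0$ components $Z$ to consider. We may take $B_1=dN2^NB_0^2$. \qed

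\medskip

The next step is to produce one jet differential, with constants independent of $p$. In what follows we make finitely many choices on the generic fiber of $\cX$. Each time we invert an element of $A$, without further mention, so that the chosen objects and their stated properties extend to all fibers.

\begin{lemma}\label{exist}
Given $e\geq1$ there are integers $n_0,r,\Lambda\geq 1$ with the following property. Set $\cL=n_0(H-2eK)$. For almost every specialization $X$, and for every integer $q$ that is large enough in terms of $X$, we have
$$H^0(X_0,\cF_{\Lambda q}\otimes q\cL)\neq 0.$$
\end{lemma}

{\it Proof}. Choose a birational morphism $\mu:\tX\ra X$, with $\tX$ smooth and projective, such that $\mu^*\Omega_X$ has a filtration whose quotients are line bundles $L_1,\dots,L_d$. For instance, resolve the closure of a rational section of the flag bundle. Then $\sum L_j=\mu^*K$. Choose $n_0$ such that $n_0\mu^*H=D+E$ with $D$ very ample and $E$ effective.

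Put $\psi=h^0-h^1$ on $\tX_0$. By the long exact sequence, the value of $\psi$ on an extension is at least the sum of its values on the two pieces. We claim there is a constant $c_1$, independent of the specialization, such that
\begin{equation}\label{lip}
\psi\Big(qD+\sum b_jL_j\Big)\geq\psi(qD)-c_1|b|(q+|b|)^{d-1}
\end{equation}
for $q\geq 1$ and $b\in{\mathbb Z}^d$, where $|b|=\sum|b_j|$. Indeed, write each $L_j$ as a difference of very ample bundles, and let $D_1,D_2,\dots$ be these bundles together with $D$. Adding or subtracting one $D_i$ changes each $h^l$ by at most the total dimension of the cohomology of a line bundle on a smooth member of $|D_i|$. By induction on the dimension, the cohomology of $\sum n_iD_i$ on a fixed smooth complete intersection $X'$ of such divisors has dimension $O((1+\sum|n_i|)^{\dim X'})$. Only finitely many $X'$ are needed, and the constants depend only on the numbers $h^l(\cO_{X'})$. This proves (\ref{lip}).

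By (\ref{graded}), the bundle ${\mathcal G}_m=\mu^*(\cF_m\otimes q\cL)(-qE)$ has a filtration whose quotients are the line bundles
$$N(l)=qD+\sum_j b_j(l)L_j,\qquad b_j(l)=\sum_{i=1}^r p^il_{ij}-2en_0q.$$
Here $l=(l_{ij})$ runs through the $r\times d$ matrices of non-negative integers with $\wt(l):=\sum ip^il_{ij}\leq m$. Put
$$h=1+\frac12+\dots+\frac1r,\qquad \kappa=\frac{2en_0}{h},\qquad \Lambda=4en_0dr.$$
Let $\xi_{ij}$ be independent exponential random variables of mean $1$, and consider the random matrix $l_{ij}=\lfloor \kappa q\,\xi_{ij}/(ip^i)\rfloor$. The probability of a given $l$ is proportional to $\exp(-\wt(l)/\kappa q)$, a decreasing function of $\wt(l)$.

Suppose $H^0({\mathcal G}_{\Lambda q})=0$. Then for all $m\leq\Lambda q$ we have $H^0({\mathcal G}_m)=0$, so that
$$\sum_{\wt(l)\leq m}\psi(N(l))\leq\psi({\mathcal G}_m)\leq 0.$$
By partial summation,
\begin{equation}\label{negative}
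\bE\big[\psi(N(l))\cdot 1_{\wt(l)\leq\Lambda q}\big]\leq 0.
\end{equation}
On the other hand $\bE[\wt(l)]\leq dr\kappa q\leq\Lambda q/2$, so the event $\wt(l)\leq\Lambda q$ has probability at least $1/2$. Also
$$b_j(l)=\kappa q\,\zeta_j+O(1),\qquad \zeta_j=\sum_{i=1}^r\frac{\xi_{ij}-1}{i},$$
where the error is bounded independently of $q$. Divide (\ref{negative}) by $q^d$ and use (\ref{lip}). If (\ref{negative}) holds for infinitely many $q$, we get in the limit
\begin{equation}\label{limit}
\frac{D^d}{2\,d!}\leq c_1\,\bE\big[\kappa|\zeta|(1+\kappa|\zeta|)^{d-1}\big].
\end{equation}
The products
$$\bE[\exp(\pm\zeta_j/2)]=\prod_{i=1}^r\frac{\exp(\mp 1/2i)}{1\mp 1/2i}$$
converge as $r\ra\infty$. So each moment of $|\zeta|$ is bounded independently of $r$, while $\kappa\ra0$. Hence we can fix $r$, independently of the specialization, so that (\ref{limit}) fails. Then $H^0({\mathcal G}_{\Lambda q})\neq0$ for all large $q$. The lemma follows because $E$ is effective and $\mu_*\cO_{\tX_0}=\cO_{X_0}$. \qed

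\medskip

We now fix notation for the next two lemmas. Choose a finite flat linear projection $\rho:X\ra\bP^d$, of degree $n_1$, with $\rho^*\cO(1)=H$. Let $\Delta$ be its ramification divisor and let $T_0,\dots,T_d$ be the homogeneous coordinates. Choose a form $\Xi$, of degree $b$ and non-zero on every fiber, which is divisible by $T_0\cdots T_d$ and satisfies $\operatorname{div}(\rho^*\Xi)\geq\Delta$. The open set $U=\{\Xi\neq0\}\subset X$ is a chart, with coordinates $x=(T_1/T_0,\dots,T_d/T_0)$. Thus $J^r_0(U)$ is finite and \'etale over an open subset of $\bG$, and indices make sense on it.

By Lemma \ref{exist} we can choose {\it a power $q$ of $p$} and a section
$$0\neq s\in H^0(X_0,\cF_{\Lambda q}\otimes q\cL).$$
Trivialize $\cL$ locally on $U_0$ and expand $s(x+w)=\sum s_\alpha w^\alpha$. The transition functions of $q\cL$ are $q$-th powers of functions on $X_0$, so translation by $w$ changes them only by terms of degree $\geq q$. Translation also does not increase weights. Hence, for $\deg\alpha<q$, the coefficient $s_\alpha$ is a well defined section of $\cF_{\Lambda q}\otimes q\cL$ over $U_0$.

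\begin{lemma}\label{derive}
Let $a=b(r+2)$ and $\deg\alpha<q$. Then $\Xi^{(r+2)\deg\alpha}s_\alpha$ extends to an arithmetic jet differential on $X$, of weight $\leq\Lambda q$, with values in $q\cL+(a\deg\alpha)H$.
\end{lemma}

{\it Proof}. The bound on the weight holds on a dense open set, so only regularity has to be checked. Let $(U',y)$ be a chart on which $\cL$ is trivial and which $\rho$ maps into a standard open set $\{T_i\neq 0\}$. Let $x'$ be the standard affine coordinates there, $J=\partial x'/\partial y$, and $j=\det J$. The function $\gamma=\Xi/T_i^b$ is divisible by $j$ on $U'$.

Put $S=\cO(J^r_0(U'))[w]/(w)^q$. Let $z\in U'(W(S))$ be the universal point, and let ${\mathfrak n}$ be the kernel of $W(S)\ra W(S/(w))$, a nilpotent ideal. We evaluate $J,j,\gamma$ at $z$. Since $[\gamma_0]-\gamma\in VW(S)$, the binomial theorem gives $[\gamma_0]^{r+2}\in\gamma^2W(S)$. Now the translation action of $\bA^d$ extends to $\bP^d$. So the translate of $\rho(z)$ by $[\gamma_0]^{r+2}w$ has coordinates $x'(z)+j^2v$ for some $v\in{\mathfrak n}^d$.

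We lift this translate to $U'$ by Newton's method. For $u\in{\mathfrak n}^d$ let $z'$ be the point congruent to $z$ mod ${\mathfrak n}$ with $y(z')=y(z)+jJ^{\rm adj}u$, where $J^{\rm adj}$ is the adjugate matrix. Taylor's formula gives
$$x'(z')=x'(z)+j^2(u+Q(u)),$$
where $Q$ has no constant or linear terms. The equation $u+Q(u)=v$ is solved by iteration, as ${\mathfrak n}$ is nilpotent.

For this $z'$ the value $s(z')$ lies in $S$. Over $U\cap U'$ we have $x(z')=x(z)+[\gamma_0]^{r+2}w$. So by (\ref{witt}) the coefficient of $w^\alpha$ in $s(z')$ is $\gamma_0^{(r+2)\deg\alpha}s_\alpha$, which is therefore regular on $J^r_0(U')$. \qed

\begin{lemma}\label{norm}
There is a non-zero polynomial $P$ on $\bG$ such that $\ind_{x(z)}P\geq\ind_zs$ for all $z\in J^r_0(U)(k)$, and $\deg P\leq\lambda_0q$ for a constant $\lambda_0\geq 1$ independent of the specialization and of $q$.
\end{lemma}

{\it Proof}. Put $\nu_{ij}=x_{ij}/x_{0j}^{p^i}$ for $i\geq1$. The $j$-th coordinate of $x$ is then the Witt vector $[x_{0j}]\cdot(1,\nu_{1j},\dots,\nu_{rj})$. Over $U_0$ write $s=\sum c_\beta\nu^\beta$, where the monomials have weight $\leq\Lambda q$ and the $c_\beta$ are sections of $q\cL$. We claim that the poles of each $c_\beta$ on $X_0$ are bounded by $r\Lambda q\Delta$.

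Fix a prime divisor of $X_0$, and let $\epsilon$ be its multiplicity in $\Delta$. Around its generic point choose $y,x',J$ as in the previous proof. By Lemma \ref{weights},
$$x'_i=J^{(p^i)}y_i+Q_i(y_1,\dots,y_{i-1}),$$
with $Q_i$ regular of weight $\leq ip^i$. It follows by induction that $y_i$ is a polynomial in $x'_1,\dots,x'_i$ whose coefficients have poles of order $\leq i^2p^i\epsilon$. Indeed $Q_i$ contributes at most $(i-1)ip^i\epsilon$, and the inverse of $J^{(p^i)}$ contributes at most $p^i\epsilon$. So $s$, as a polynomial in $x'_1,\dots,x'_r$, has poles of order $\leq r\Lambda q\epsilon$. The entries of $x'$ are Laurent monomials in those of $x$. Hence by (\ref{witt}) the entries of $x'_i$ are polynomials in $\nu$ with regular coefficients. This proves the claim.

Choose $b'$ and a section $\tau$ of $b'H-\cL$ that is non-zero on every fiber. Set $b''=b'+br\Lambda$ and $s'=\tau^q\,\Xi^{r\Lambda q}s$. Then $s'$ is a non-zero polynomial in $\nu$ with coefficients in $H^0(X_0,b''qH)$. Its norm under $\rho$ is a non-zero polynomial in $\nu$, of weight $\leq n_1\Lambda q$, whose coefficients are forms of degree $n_1b''q$. Put $T_0=1$ in the norm and multiply by $(x_{01}\cdots x_{0d})^{n_1\Lambda q}$. The result is a polynomial $P$ on $\bG$ of degree $\leq n_1(b''+d\Lambda)q$.

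The expansion of $P$ at $x(z)$ is a unit times the product of the expansions of $s'$ at the $n_1$ points above $x(z)$. In particular it is divisible by the expansion of $s$ at $z$. This gives the inequality of indices. \qed

\bigskip

{\it Proof of Theorem \ref{main}}.
Take $n_0,r,\Lambda$ from Lemma \ref{exist}, $a$ from Lemma \ref{derive}, and $\lambda_0$ from Lemma \ref{norm}. Take $B_0,B_1$ from Lemma \ref{roth} with $\lambda=a\lambda_0$. None of these depends on the specialization, so after inverting $B_0!$ in $A$ we may assume $p>B_0$.

Choose $q$ and $s$ as above, and put $\sigma=q/a$ and $t=2n_0q$. By Lemma \ref{derive} the sections
$$T_0^{\,n_0q-a\deg\alpha}\ \Xi^{(r+2)\deg\alpha}\ s_\alpha,\qquad \deg\alpha<\sigma,$$
are arithmetic jet differentials of weight $\leq\Lambda t$ with values in $q\cL+n_0qH=t(H-eK)$. Let $z$ be a common zero of these sections lying over $U_0$. Then $\ind_zs\geq\sigma$. So the polynomial $P$ of Lemma \ref{norm}, which has degree $\leq\lambda\sigma$, has index $\geq\sigma$ at $x(z)$. By Lemma \ref{roth} there is a non-zero form $Q$ of degree $B_1$, independent of $z$, that vanishes at $\rho(\pi(z))$. We take for $Y$ the divisor of $\rho^*(\Xi Q)$, and $B=b+B_1$. \qed

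\bigskip

{\it Proof of Theorem \ref{gentype}}.
Since $K$ is big there is an $e$ for which $eK-2H$ has a section $\tau$ that is non-zero on every fiber. Apply Theorem \ref{main} with this $e$, and enlarge $Y$ and $B$ so that $Y$ contains the zeros of $\tau$. Multiplying the jet differentials by $\tau^t$, we get sections $s_i$ of $\pi^*(-tH)$ on $J^r_0(X)$ with no common zero over $X_0\setminus Y$. They pull back to $J=J^{r'}_0(X)$ for all $r'\geq r$.

1) For $h\in H^0(X_0,tH)$ the product $s_ih$ is a function on $J$. The set where it does not vanish is a principal open subset of the affine scheme $\pi^{-1}\{h\neq0\}$. So this set is affine, and its ring is $\cO(J)[1/s_ih]$. Hence $J\ra\Spec\cO(J)$ is an open immersion on the union of these sets, which contains $\pi^{-1}(X_0\setminus Y)$. Two distinct points of $X(R)$ have distinct images in $J^{r'}_0(X)(k)=X(R/p^{r'+1}R)$ for large $r'$. This gives the statement on separation.

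2) As $\pi$ is affine, a complete irreducible curve in $J^r_0(X)$ has non-constant image in $X_0$. So $\pi^*(-tH)$ has negative degree on it, and all the $s_i$ vanish on it.

3) Let $T$ be the column of homogeneous coordinates of $\bP^{n-1}$. Extend $\phi$ to $R[T]$ by $\phi(T)=(1+p\alpha)T^{(p)}$. This lift of Frobenius defines a ring homomorphism $R[T]\ra W(R[T])$ with ghost components $\phi^i$, hence a homomorphism $R[T]\ra W(k[T])$. The $i$-th component of the image of a form of degree $m$ is a form of degree $mp^i$. Let $X^\alpha\subset X_0$ be the closed subscheme cut out by the components of the equations of $X$. The homomorphism gives a section $X^\alpha\ra J^r_0(X)$ of $\pi$ over $X^\alpha$. By 2), all components of $X^\alpha$ of positive dimension lie in $Y$. By B\'ezout's inequality $X^\alpha$ has at most $(mp^r)^d\deg X$ isolated points.

If $\d u=\alpha u^{(p)}$ then $\phi(u)=(1+p\alpha)u^{(p)}$, so evaluation at $u$ commutes with $\phi$. Hence, if $u$ represents a point of $X(R)$, its reduction lies in $X^\alpha$. It remains to see that the reduction determines the point. Let $u,v$ be two solutions with the same reduction in $\bP^{n-1}(k)$. Multiplying $v$ by a Teichm\"uller lift, which preserves the equation, we may assume $u\equiv v$ mod $p$. If $u\equiv v$ mod $p^i$ with $i\geq1$ then $u^{(p)}\equiv v^{(p)}$ mod $p^{i+1}$, so $\phi(u)\equiv\phi(v)$ mod $p^{i+1}$. By induction $u=v$. \qed

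\bigskip

{\it Proof of Theorem \ref{height}}.
1) By Theorem \ref{main} there is a jet differential $s$ of weight $\leq\Lambda t$, with values in $t(H-eK)$, such that $s(z)\neq0$. Then $s(z)$ is a rational section of $tf^*(H-eK)$ whose poles are bounded by $\Lambda tN(z)$. Taking degrees gives the inequality.

2) Let $\tilde f:\tilde C\ra X$ be the lift and fix a point $c_0\in C$. We construct, by induction on $i$, a rational section $z_i$ of $J^i_0(\tilde C)\ra C$ with $N(z_i)\leq 4g\,c_0$. For $i=0$ take the identity. Given $z_{i-1}$, attach to each non-empty open subset of $C$ the set of lifts of $z_{i-1}$ that satisfy the required bound on that subset. By Lemma \ref{weights} these sets form a torsor under the line bundle
$$(F^{i*}T_C)(4gip^i\,c_0).$$
Its degree is $p^i(4gi-2g+2)>2g-2$. So its $H^1$ vanishes and $z_i$ exists. Let $z$ be the image of $z_r$ under $\tilde f$. Applying Lemma \ref{weights} on $\tilde C$ to the pull-backs of coordinates of $X$, we get $N(z)\leq 4g\,c_0$. We conclude by 1). \qed

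\bigskip

{\it Proof of Corollary \ref{complex}}.
Choose a model $\cX$ of $X$ over a finitely generated ring $A\subset{\mathbb C}$, and take $r,\Lambda,B$ from Theorem \ref{main}. Let $Z$ be the closure of the union of the images of all $f$ that violate the inequality. Suppose $Z=X$. Then there are finitely many such maps $f_i:C_i\ra X$ for which
$$H^0(X,BH)\ra\bigoplus_i H^0(C_i,Bf_i^*H)$$
is injective. Enlarge $A$ so that the $f_i$ are defined over it, the $C_i$ are smooth and projective over it, and the map above is injective on all fibers. After inverting one more element we may assume that $A$ is smooth over ${\mathbb Z}$ and that Theorem \ref{main} applies to all its specializations, with the same constants. By smoothness any homomorphism $A\ra k$ lifts to $R$, so specializations exist. For any one of them, assertion 2) of Theorem \ref{height} shows that $Y\in|BH|$ contains the reductions of all the $f_i(C_i)$. This contradicts the injectivity. \qed

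\end{document}
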